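# A mass gap for non-abelian Yang–Mills–Chern–Simons theory on a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kogut–Susskind Hamiltonian in 2+1 dimensions, with a Chern–Simons term of level $k$, for a compact, simple, simply connected group. For large $k$ and coupling of order $k^{-1/2}$ we prove that it has a spectral gap, uniformly in the size of the lattice and in $k$, on a closed surface of any genus. The states below the gap are locally indistinguishable, and their number is given by the Verlinde formula. The proof uses the harmonic approximation only up to a fixed length scale. Larger scales are controlled by a contraction estimate along a path of Hamiltonians joining each lattice to a coarser one.

## 1. Introduction

We begin by recalling how the two kinds of three-dimensional gauge theory are expected to be related. The Chern–Simons action
$$S_{CS}=\frac{k}{4\pi}\int \mathrm{tr}\Big(A\,dA+\tfrac23A^3\Big)$$
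is of first order. On $\Sigma\times\mathbb R$ its phase space is the moduli space of flat connections on $\Sigma$. Its quantization is a finite-dimensional space, whose dimension is the Verlinde number [W].

Adding the Yang–Mills action restores the local degrees of freedom. In the linearized theory they are massive [DJT]. One therefore expects the full theory to have a gap, and to reduce below the gap to Chern–Simons theory; see for instance [KKN].

Combinatorial quantization [FR, AGS, BR] puts the topological theory on a lattice by replacing the gauge group with a quantum group. Buffenoir [Bu] proposed a three-dimensional lattice theory of this kind as a regularization of Witten's integral. In these constructions the quantum group, and with it the Verlinde number, is an input. Here the links take their values in the ordinary group $G$, and the low energy spectrum has to be derived. We have two aims:

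- to prove that the lattice theory has a gap which is uniform in the volume (Theorem 1);
- to show that the number of states below the gap is the Verlinde number (Theorem 2).

For non-abelian lattice gauge theories a gap is classical at strong coupling [OS]. There are recent results for anisotropic couplings [Sh] and for twisted compactifications to two dimensions [Mi]. At weak coupling in three dimensions a gap is known for $U(1)$ [GM]. Abelian lattice Chern–Simons and Maxwell–Chern–Simons theories can be solved exactly [ES, P, XC]. A non-abelian lattice Chern–Simons term is discussed in [Ch], and chiral lattice states are built from vertex algebras in [So]. To our knowledge, no volume-uniform gap was known at weak coupling for a pure gauge theory with a non-abelian Lie group and two large spatial directions.

The difficulty is that the harmonic approximation holds only on bounded regions. At fixed $k$ and large distances the non-abelian structure matters. The stability theorems for topological order [BHM, MZ] need an exactly frustration-free model to start from, and we have none.

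We take from those papers the relative bound and the continuity argument. We also use quasi-adiabatic continuation [HW, BMNS], Kitaev's redistribution of energy by currents [K, App. D], and the idea of entanglement renormalization [V, SM]. The main new step is Proposition 3, which controls all scales by estimates at a single scale.

Section 2 defines the theory and a path of Hamiltonians which halves the lattice. Section 3 contains the local computations, and Section 4 the locality estimates for unbounded interactions. The theorems are proved in Sections 5 and 6.

## 2. Lattice gauge theory with a Chern–Simons term

### 2.1 The line bundle and the Hamiltonian

Let $G$ be a compact, simple, simply connected group of unitary matrices. Normalize the inner product on $\mathfrak g$ so that $\eta=\frac1{12}\langle\theta^L,[\theta^L,\theta^L]\rangle$ generates $H^3(G,\mathbb Z)$. The exponential maps $\{\xi:\|\mathrm{ad}\,\xi\|<2\pi\}$ diffeomorphically onto an open set $G^\circ$. Its complement, the *wall*, has codimension 3. Let $\varpi$ be the radial primitive of $\eta$ on $G^\circ$.

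Let $\Sigma$ be a closed connected oriented surface of genus $g$. Let $\Lambda_0$ be a decomposition of $\Sigma$ into squares, at least three of which meet at each vertex. Dividing each square into $L^2$ plaquettes, $L=2^n$, gives the lattice $\Lambda_n$. Plaquettes have side 1, and $B(x,r)$ denotes a ball.

Give each face $P$ a base corner, and let $U_P=U_1\cdots U_m$ be its holonomy. Put
$$\omega_P=U_P^*\varpi+\tfrac12\sum_{j}\big\langle (U_1\cdots U_{j-1})^*\theta^L,\;U_j^*\theta^R\big\rangle,\qquad \omega=\sum_P\omega_P .$$
This form is defined on the set $\mathcal C$ of lattice connections with all $U_P\in G^\circ$. One has $d\omega_P=\sum_jU_j^*\eta$, so $\omega$ is closed. It is gauge invariant. Up to a sign convention, its moment map at a vertex $v$ is the sum of $\log U_P$ over the faces based at $v$. This is the usual finite-dimensional form of the Atiyah–Bott structure [J, AMM].

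**Lemma 1 (Chern–Simons bundle).** *There is a unique Hermitian line bundle with connection $(\mathcal L,\nabla)$ on $\mathcal C$ with curvature $-2\pi i\omega$, and the gauge action lifts to it. The space $\mathcal H=L^2(\mathcal C,\mathcal L^k)$ can be identified with $\bigotimes_eL^2(G)$ so that covariant derivatives along a link, and gauge transformations at a vertex, act on nearby factors only.*

*Proof.* The complement of $\mathcal C$ has codimension 3 in a 2-connected manifold. So $\mathcal C$ is simply connected, and $H_2(\mathcal C)$ is generated by small spheres linking the walls. On such a sphere the period of $\omega$ is, up to sign, the integral of $\eta$ over the $SU(2)$ of the highest root, which is 1. This gives $\mathcal L$. Kostant's formula gives the lift.

The same argument gives a bundle $\mathcal L_P$ for each closed form $\omega_P-\sum_jU_j^*\varpi$. It depends only on the links of $P$. By uniqueness $\mathcal L=\bigotimes_P\mathcal L_P$ where all links lie in $G^\circ$. Choose a Borel unit section of each $\mathcal L_P$, obtained near the trivial connection by radial parallel transport. $\square$

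We write $\mathfrak A(x,r)$ for the algebra of all bounded operators on the factors in $B(x,r)$. Gauge invariant vectors are called *physical*.

As with Lüscher's topological charge [L], the Chern–Simons term is singular on some exceptional configurations, and we switch off the electric term there. Fix a smooth class function $\sigma$ which is positive on $G^\circ$, equals 1 near the identity, and vanishes to infinite order on the wall. It may equal 1 outside an arbitrarily small neighbourhood of the wall. If the link $e$ separates the plaquettes $p$ and $p'$, put $\rho_e=\sigma(U_p)\sigma(U_{p'})$.

**Definition 1 (Hamiltonian).** For $\lambda>0$,
$$H_n=\frac1k\sum_e(\rho_e\nabla_e)^*(\rho_e\nabla_e)+\lambda k\sum_p|U_p-1|^2,\qquad |U-1|^2=2\,\mathrm{Re\,tr}(1-U).$$

This is the Hamiltonian of [KS], with the derivatives replaced by those of $\mathcal L^k$.

**Theorem 1 (mass gap).** *Fix $G,\Lambda_0,\sigma,\lambda$. There is $\gamma>0$ such that for every $N$ there are $k_0,n_0,C$ with the following properties, for all $k\ge k_0$ and $n\ge n_0$.*

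1. *The physical spectrum of $H_n$, with bottom $E_0$, lies in $[E_0,E_0+L^{-N}]\cup[E_0+\gamma,\infty)$. The spectral projector $\Pi$ of the first interval has finite rank, independent of $n$.*
2. *For every $O\in\mathfrak A(x,\sqrt L)$ there is a scalar $c$ with $\|\Pi O\Pi-c\Pi\|\le CL^{-N}\|O\|$.*

**Theorem 2 (Verlinde formula).** *After increasing $k_0$, the rank of $\Pi$ is $\sum_\mu S_{0\mu}^{\,2-2g}$. Here $\mu$ runs over the integrable weights of level $k$, and $S$ is the modular matrix.*

**Remark.** The correlation length of the linearized theory is of order $\sqrt\lambda$ for large $\lambda$, and $\lambda$ is arbitrary. However, $k_0$ depends on $\lambda$, so we do not take a continuum limit at fixed level. We also do not identify the action of the mapping class group on the ground states.

### 2.2 Fields and the blocking path

Put $\hbar=k^{-1/2}$. A *block* of $\Lambda_n$ is a plaquette of $\Lambda_{n-1}$. Using blocks as faces gives a second bundle on the connections of $\Lambda_n$, the pull-back of the bundle of $\Lambda_{n-1}$. We call the two bundles *fine* and *coarse*.

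**Lemma 2 (comparison).** *The two bundles are related by a gauge invariant Borel isomorphism which is a product of one factor for each block. Near the flat connections of a block $P$ its factor is smooth. There it changes the connection by a 1-form $\alpha_P$ which vanishes at flat connections.*

*Proof.* The form $\sum_{p\subset P}\omega_p-\omega_P$ is closed. As in Lemma 1 it defines an equivariant line bundle on the connections of $P$, and the product of these is the ratio of the two bundles.

The flat connections of $P$ form one gauge orbit. The moment map vanishes on it, and its stabilizer $G$ has no nontrivial characters. So the bundle has an invariant parallel section on this orbit. Extend it by radial parallel transport to an invariant tubular neighbourhood. Then extend it further as an invariant Borel unit section. This is possible because the generic stabilizer is the centre, which acts trivially. $\square$

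Choose smooth invariant cutoffs $\kappa_P,\kappa'_P$ with values in $[0,1]$, supported in this neighbourhood and where the relevant functions $\sigma$ equal 1. We require $\kappa_P=1$ near flat connections and $\kappa'_P=1$ on the support of $\kappa_P$.

For either bundle and $0<t\le1$, redefine $\rho_e$ as the product of

- the factors $\sigma(U_P)$ over the faces bounded by $e$;
- the factors $t+(1-t)\kappa_P$ over the blocks containing $e$.

A *site* is a link or a plaquette. The *fields* are the components of
$$Z_e=-i\hbar\rho_e\nabla_e,\qquad Z_p=\hbar^{-1}(U_p-1).$$
Each is covariant at one vertex. Put $\mathcal Z_y=Z_y^*Z_y$, summed over components, and $\mathcal Z_D=\sum_{y\in D}\mathcal Z_y$. Monomials in the fields are written $Z^\alpha$.

Let $\mathcal F$ denote smooth functions of boundedly many nearby links, with derivatives bounded uniformly in $k,n,t$. Every factor of $\rho_{e'}$ which depends on $U_e$ is also a factor of $\rho_e$. Hence
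$$[Z_y,Z_{y'}]\in\mathcal F+\hbar\mathcal FZ_y+\hbar\mathcal FZ_{y'},\qquad [Z_y,\mathcal F]\subset\hbar\mathcal F,\qquad Z_y^*-Z_y\in\hbar\mathcal F, \tag{1}$$
and distant fields commute.

Let $H^f_t$ be given by Definition 1 with the new $\rho_e$, so that $H^f_1=H_n$. Let $H^c_t$ be given by the same formula in the coarse bundle, with the connection modified by $\sum_P\kappa'_P\alpha_P$. As $t\downarrow0$, both forms decrease to the same form, under the isomorphism of Lemma 2.

We also use *block coordinates*. They consist of

- the links of $\Lambda_{n-1}$;
- for each new vertex, the transport to it from a fixed nearby old vertex;
- for each block, three of its four plaquette holonomies, transported to its base corner and denoted $Y_1,Y_2,Y_3$.

This change of variables is local and preserves Haar measure. In the coarse bundle put
$$H^{dec}=H_{n-1}+\sum_PH_P^{osc}+H^{gauge},\qquad H^{osc}_P=\sum_{i=1}^3\big(\hbar^2\Delta_{Y_i}+k|Y_i-1|^2\big).$$
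Laplacians are taken to be nonnegative. The operator $H^{gauge}$ is the sum of the terms $\hbar^2\Delta$ in the transport variables, multiplied at the midpoint of a coarse link $E$ by $\rho_E^2$. It vanishes on physical vectors. For large $k$, the harmonic approximation shows that $H_P^{osc}$ has a unique, invariant ground state with bounded energy and a gap bounded below.

**Definition 2 (blocking path).** The path from level $n-1$ to level $n$ consists of

1. the straight segment from $H^{dec}$ to $H^c_1$;
2. the operators $H^c_t$, with $t$ decreasing from 1 to a small $t_0=t_0(n,k)$ chosen in Section 5;
3. a jump to $H^f_{t_0}$;
4. the operators $H^f_t$, with $t$ increasing to 1.

Every Hamiltonian $H$ on this path has the form
$$H=\sum_yh_y,\qquad h_y=\sum_{i,j\text{ near }y}Z_i^*A^y_{ij}Z_j\ \ge\ c\,\mathcal Z_y. \tag{2}$$
Each $h_y$ is gauge invariant, the matrix $A^y$ is real symmetric with entries in $\mathcal F$, and the inequality holds pointwise. The fields $Z_e$ are a frame for a complete metric on the open set where the bundle is defined. So all local forms are closed unambiguously, and compactly supported smooth sections are a core for every power of $H$ [C].

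**Conventions.** Until Section 6, $H$ is any Hamiltonian on these paths. Constants $c,C$ do not depend on $H,n,k$, or on the length $\ell$ introduced below. We choose in turn an exponent $\nu$, an integer $m$, a length $\ell$ which is a power of 2, and $k_0$, each large in terms of the preceding ones. We always assume $L\ge\ell^2$.

In an expression $\ell^{C}$, the exponent is independent of $\nu$ and $m$. A quantity is *negligible*, written $\mathrm{negl}$, if these choices can make it smaller than any prescribed power of $1/\ell$, uniformly in $H$ and $n$. Only finitely many such powers will be needed.

## 3. Local computations

### 3.1 The linear theory

Linearize at the trivial connection. The component of $Z_p$ normal to $\mathfrak g$ is $O(\hbar|Z_p|^2)$ and drops out. We obtain $\dim G$ copies of a system of real fields $z=(E_e,F_p)$ with
$$[z_i,z_j]=i\Omega_{ij},\qquad H=\langle z,Az\rangle,\qquad c\le A\le C .$$
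Up to signs, $\Omega(u,f)=(2\pi\omega u+d^Tf,\,-du)$, where $d$ is the lattice curl. The Gauss law is $\mathcal Gz=0$. It says that the divergence of $E$ at $v$ is $\pm2\pi$ times the flux through the faces based at $v$. Gauge invariance gives $\mathcal G\Omega=0$.

**Lemma 3 (topological mass).** *The matrix $\mathcal G$ has a bounded right inverse $\mathcal R$ of finite range. The range of $\Omega$ is $\ker\mathcal G$, and its nonzero singular values are bounded below.*

*Proof.* To produce a unit charge at $v$, put flux in a nearby plaquette and carry the resulting charge to $v$ along a line of electric field. This defines $\mathcal R$.

The projector $1-\mathcal{RG}$ onto $\ker\mathcal G$ has finite range. So it suffices to write each $(E,F)\in\ker\mathcal G$ of bounded support as the image under $\Omega$ of a vector with bounded support and comparable norm.

Summing the Gauss laws gives $\sum_pF_p=0$. Hence $F=-du$, with $u$ supported in a bounded disc. Then $(E,F)-\Omega(u,0)=(E',0)$ lies in $\ker\mathcal G$. So $E'$ is divergence free, and $E'=d^Tf$ with $f$ supported in a bounded disc. $\square$

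Let $P_+,P_-,P_0$ be the positive, negative and null spectral projectors of $\mathsf M=iA^{1/2}\Omega A^{1/2}$. Put $\Gamma=\mathsf MP_+$. By Lemma 3, $\Gamma\ge c_0P_+$ with $c_0>0$. These matrices and $A^{\pm1/2}$ are analytic functions of finite range matrices, with uniform bounds. Their entries therefore decay exponentially, by the Combes–Thomas estimate.

Put $a=P_+A^{1/2}z$ and $b=P_0A^{1/2}z$. Then
$$A^{1/2}z=a+\bar a+b,\qquad [a_i,\bar a_j]=\Gamma_{ij},\qquad [a_i,a_j]=0,\qquad [H,a]=-2\Gamma a. \tag{3}$$
Also $b=P_0A^{1/2}\mathcal R\,\mathcal Gz$ vanishes by the Gauss law.

We now fix $\gamma\le c_0/10$, so small that the gap of $H^{osc}_P$ is at least $10\gamma$.

In the nonlinear theory, $a_y,\bar a_y,b_y$ denote the same combinations of fields. They are truncated at distance $\ell/10$, and each field is parallel transported to $y$ along a shortest path.

On a disc, a smooth covariant function of the links equals its value at flat connections plus $\hbar\sum f_pZ_p$. The functions $f_p$ do not depend on $k$. Consequently, identities of bounded degree in the linear theory hold in the nonlinear one, on balls of radius $O(\ell)$, up to polynomials in the fields with negligible coefficients.

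### 3.2 Decomposition into positive terms

**Proposition 1.** *One can write $H=E_*+\sum_xT_x$, where $E_*$ is a number and $T_x$ is a gauge invariant quadratic polynomial in the fields, supported in $B(x,\ell)$. It satisfies*
$$T_x\ge c\,a_x^*a_x,\qquad T_x\ge c\,\mathcal Z_x-C. \tag{4}$$
*On physical vectors, $T_x$ is a combination of the $a_y^*a_y$ with bounded coefficients, plus a polynomial with negligible coefficients.*

*Proof.* In the linear theory $A=\sum_yA^y$. Also $A=\sum_yN^y$, where $N^y$ is the matrix of the form $|a_y|^2+|\bar a_y|^2+|b_y|^2$. Put $\delta^y=N^y-A^y$ and
$$j^{yy'}_{il}=\tfrac12\delta^y_{il}\,(1_{y'=i}+1_{y'=l})-(y\leftrightarrow y').$$
This is antisymmetric in $y,y'$, it decays exponentially in all distances, and $\sum_{y'}j^{yy'}=\delta^y$.

Let $\varphi(x,y)$ be $e^{-\beta d(x,y)}$, normalized so that $\sum_x\varphi(x,y)=1$. Put
$$J^{xx'}=\sum_{y,y'}\varphi(x,y)\varphi(x',y')\,j^{yy'} .$$
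Then $J$ is antisymmetric and $\sum_{x'}J^{xx'}=\sum_y\varphi(x,y)\delta^y$. Since $\sum_{y,y'}j^{yy'}=0$ and $\varphi$ varies slowly,
$$|J^{xx'}_{il}|\le C\beta\,\varphi(x,i)\varphi(x',i)\,e^{-c\,d(i,l)}. \tag{5}$$

Keep only the entries with $i,l$ within $\ell/10$ of both $x$ and $x'$. Regard $J^{xx'}$ as a form in the fields $Z$, using one fixed parallel transport for each pair $i,l$. Truncate $\varphi$ at distance $\ell/10$ and renormalize it. Set
$$q_x=\sum_y\varphi(x,y)h_y+\sum_{x'}J^{xx'}.$$
Then $\sum_xq_x=H$ exactly. Fix $\beta$ small. By (2) and (5), at every configuration,
$$q_x(\psi)\ge c\sum_y\varphi(x,y)|Z_y\psi|^2\ge c\,|a_x\psi|^2+c\,|Z_x\psi|^2. \tag{6}$$

Put $B=B(x,\ell/2)$. Let $\vartheta$ be a smooth cutoff which equals 1 when all plaquettes of $B$ are within $e^{-\ell}$ of the identity, and vanishes unless they are within $2e^{-\ell}$. On its support,
$$q_x(\psi)=\sum_y\varphi(x,y)\big(|a_y\psi|^2+|\bar a_y\psi|^2+|b_y\psi|^2\big)+O(e^{-c\ell})\sum_{y\in B}|Z_y\psi|^2 .$$
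Integrating by parts turns $\int\vartheta\,(|\bar a_y\psi|^2-|a_y\psi|^2)$ into $\dim G\,\Gamma_{yy}\int\vartheta|\psi|^2$. The error is $O(e^{-c\ell})\langle\psi,(1+\mathcal Z_B)\psi\rangle$ when $k$ is large.

For the part with weight $1-\vartheta$, use (6) and the bound $1-\vartheta\le C_\ell\hbar^2\sum_{p\in B}|Z_p|^2$. With $c_x=\dim G\sum_y\varphi(x,y)\Gamma_{yy}$ and $\epsilon=e^{-c\ell}$, we get
$$q_x-c_x\ge c\,a_x^*a_x-\epsilon^2(1+\mathcal Z_B).$$
The error is absorbed by taking
$$T_x=(1-\epsilon)(q_x-c_x)+\epsilon\Big(1+\sum_{y\in B}\frac{h_y}{|B(y,\ell/2)|}\Big).$$
The last assertion follows from (3). $\square$

### 3.3 Local uniqueness of the vacuum

Let $Q_v$ be the projector onto the complement of the vectors invariant at $v$. For a set $D$, let $\mathcal T_D$ be the sum of the $T_y$ and $Q_v$ with $y,v\in D$.

**Lemma 4.** *Let $\ell\le r\le\ell^4$ and $100r\le L$. For each $R\in\mathfrak A(x,r)$ there is a number $c_R$ such that, for all $\psi$,*
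$$\big|\,\|R\psi\|-c_R\|\psi\|\,\big|\le\|R\|\Big(\ell^C\|\mathcal T_{B(x,8r)}^{1/2}\psi\|+\mathrm{negl}\,\|\psi\|\Big).$$

*Proof.* **Coordinates.** Choose discs $X$ and $D$, made of faces, with
$$B(x,r+10)\subset X\subset B(x,2r),\qquad B(x,6r)\subset D\subset B(x,7r).$$
At the cost of the terms $Q_v$, we may assume that $\psi$ is invariant at the vertices of $D$. We may then replace $R^*R$ by its gauge average $O$.

Choose a maximal tree of $D$, rooted on $\partial D$, which contains all but one link of $\partial D$ and all but one link of $\partial X$. Set its links equal to 1. Tree paths to vertices outside the interior of $X$ avoid that interior, so the gauge fixing at those vertices commutes with $O$. Hence $O$ becomes an operator on the non-tree links of $X$, acting by multiplication in the one that lies on $\partial X$. In the same way, the fields on interior links of $D$ differentiate only interior links.

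Cut $\psi$ off smoothly to $|U_p-1|\le\hbar^{1/2}$ for $p\subset D$. By (4) the cost is admissible. Write the remaining links of $D$ as $\exp(\hbar\xi_e)$, and compress $O$ to this chart.

The interior fields now differ from their linearizations $z$ by $O_\ell(\hbar^{1/2})$, relative to $(1+\mathcal Z_D)^{1/2}$. The $z$ are linear in $\xi$ and $\partial_\xi$. They satisfy exactly the linear commutation relations and the interior Gauss laws.

Let $W_1\subset W_2$ be the real spans of the $z$ in $B(x,2r+10)$ and in $B(x,5r)$. The only relations among these fields are interior Gauss laws. So $W_1$ and $W_2$ are subspaces of the space $W=(\ker\mathcal G)^*$ of all linear fields. The variables $\xi_e,\partial_{\xi_e}$ on which $O$ depends lie in $W_1$. Thus $O$ belongs to the von Neumann algebra generated by $W_1$.

**A finite Fock space containing $W_1$.** Identify $W$ with $\mathfrak h=\mathrm{ran}\,P_+$ by $f\mapsto a(f)+a(f)^*$, where $a(f)=\sum_y\bar f_ya_y$. Put $B=B(x,3r)$. Let $\mathfrak h_0$ be the spectral subspace of $P_+1_BP_+$ for $[\frac12,1]$. It is a complex subspace, hence a symplectic one.

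Each $f\in\mathfrak h_0$ equals $P_+1_Bf'$ with $\|f'\|\le2\|f\|$. So $a(f)=\sum_{y\in B}\bar f'_ya_y$, and $f$ is within $e^{-cr}\|f\|$ of $W_2$.

Conversely, composing with $1-\mathcal{RG}$ represents each $f\in W_1$ by coefficients of norm at most $C\|f\|$, supported within a bounded distance of $B(x,2r)$. So $f$ is exponentially concentrated on $B$, and is within $e^{-cr}\|f\|$ of $\mathfrak h_0$.

It follows that there is a real linear map $\iota:\mathfrak h_0\to W_2$, within $e^{-cr}$ of the inclusion into $W$, whose image contains $W_1$. To construct it, invert the orthogonal projection $W_1\to\mathfrak h_0$ on its image, and project to $W_2$ on the orthogonal complement. Replace $\iota$ by $\iota(\iota^\sharp\iota)^{-1/2}$, where $\sharp$ is the symplectic adjoint. It is now symplectic.

Let $\mathbf n$ be the number operator of the Fock structure transported by $\iota$, summed over colours. Its annihilators are within $e^{-c\ell}$ of bounded combinations of the $a_y$, $y\in B$. On the cut-off vectors, therefore,
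$$\mathbf n\le\ell^C\sum_{y\in B}a_y^*a_y+\mathrm{negl}\,(1+\mathcal Z_D).$$
Let $P$ be the projector onto $\ker\mathbf n$. By the Stone–von Neumann theorem, $POP=c_R^2P$ for some $c_R\ge0$. Since $1-P\le\mathbf n$, the claim follows from (4). $\square$

## 4. Low energy states and locality

It is convenient to work on all of $\mathcal H$, with the operator
$$\mathbf H=H+4\gamma\sum_vQ_v .$$
Let $E_0$ be the bottom of its spectrum. Let $\Pi_E$ be the projector onto the *physical* states of energy at most $E_0+E$. Throughout this section we assume that, for some fixed $c_1,C_1>0$,
$$H-E_0\ge c_1\mathcal Z_y-C_1\quad\text{on physical vectors, for all }y. \tag{M}$$

### 4.1 Moments and annihilators

**Lemma 5 (moments).** *For all monomials, $\|Z^\alpha\Pi_E\|\le C_{|\alpha|}(1+E)^{|\alpha|/2}$. If $w$ is a product of boundedly many factors $(t+(1-t)\kappa_P)^{-1}$, then $\|wZ^\alpha\Pi_{2\gamma}\|\le C_{|\alpha|}$ for large $k$.*

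*Proof.* Let $M_j=\max_{|\alpha|\le j}\|Z^\alpha\Pi_E\|$. These numbers are finite, by ellipticity in the frame $Z$ and the core property of Section 2.2.

Let $Y$ be a set of at most $2j+1$ sites, let $O=\mathcal Z_Y^{\,j}$, and let $\psi=\Pi_E\psi$ be a unit vector. By (1), the sum of $\|Z^\alpha\psi\|^2$ over the monomials of degree $2j+1$ on $Y$ equals $\langle O\psi,\mathcal Z_YO\psi\rangle$, up to $CM_{2j+1}M_{2j}$.

Apply (M) to the physical vector $O\psi$, and commute $H$ through $O$. As $[H,O]$ has degree at most $2j+1$,
$$M_{2j+1}^2\le CM_{2j}\big((1+E)M_{2j}+M_{2j+1}\big).$$
Also $M_{2j}^2\le CM_{2j+1}M_{2j-1}$. These two inequalities give the first claim by induction.

For the second claim, note that $[Z_y,w]\in\hbar w\mathcal F$. The localization formula gives
$$\langle w\psi,(H-E_0)w\psi\rangle\le(2\gamma+C\hbar^2)\|w\Pi_{2\gamma}\|^2 .$$
Where $w\ne1$, some plaquette is a fixed distance from the identity. So (M) gives $H-E_0\ge ck\,1_{w\ne1}-C$. Hence $\|w\Pi_{2\gamma}\|\le C$. Apply this to $w^2$ and use the Cauchy–Schwarz inequality. $\square$

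Write $\mathsf H=H-E_0+1$. Summing over dyadic energies gives $\|Z^\alpha\psi\|\le C\|\mathsf H^{|\alpha|}\psi\|$ for physical $\psi$.

**Lemma 6.** *For each $j\ge1$, $\|T_x^{\,j}\Pi_{2\gamma}\|$ is negligible.*

*Proof.* Put $w_y=e^{-\epsilon d(x,y)}$ for $d(x,y)\le\ell$, and $w_y=0$ otherwise. For a unit vector $\psi=\Pi_{2\gamma}\psi$ put $s(\psi)=\sum_yw_y\|a_y\psi\|^2$, and let $s$ be its supremum.

The vector $a_y\psi$ violates the Gauss law at one vertex only. Therefore
$$0\le\sum_yw_y\langle a_y\psi,(\mathbf H-E_0)a_y\psi\rangle\le\sum_yw_y\,\mathrm{Re}\langle a_y\psi,[H,a_y]\psi\rangle+6\gamma s .$$
In (3) we may replace $\Gamma$ by $\Gamma+c_0(1-P_+)\ge c_0$, since $a=P_+a$. Conjugation by $e^{-\epsilon d(x,\cdot)/2}$ changes this matrix by $O(\epsilon)$.

Fix $\epsilon$ small. By Lemma 5, the sum on the right is at most $-\frac32c_0\,s(\psi)+\mathrm{negl}$. Since $6\gamma<c_0$, the number $s$ is negligible. Proposition 1, Lemma 5 and the Cauchy–Schwarz inequality complete the proof. $\square$

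### 4.2 Smoothing and propagation

For $M$ large put
$$s_y=\int f(u)\,e^{iu\cdot\mathrm{Re}Z_y/M}\,du ,$$
where $f$ is an even, invariant, smooth probability density with compact support. Put
$$S_y=1-(1-s_y^2)^m,\qquad S_D=\prod_{y\in D}S_y ,$$
with the product in any order. These operators are gauge invariant contractions.

**Lemma 7 (smoothing).** *One has $\|(1-S_y)\psi\|\le CM^{-m}\sum_{|\alpha|\le m}\|Z_y^\alpha\psi\|$. Moreover*
$$Z^\alpha S_D=\sum_\beta A_\beta Z^\beta,\qquad\|A_\beta\|\le C_{m,|\alpha|}M^{|\alpha|},$$
*where $|\beta|\le|\alpha|$, and $\beta$ involves only those sites of $\alpha$ which lie outside $D$.*

*Proof.* Let $e(u)=e^{iu\cdot \mathrm{Re}Z_y/M}$. By (1), $e(u)^{-1}Z_{y'}e(u)$ is a combination of $Z_{y'}$, $Z_y$ and 1, with uniformly smooth coefficients. Also $-iMe(u)^{-1}\partial_ue(u)$ is $Z_y$ times a matrix near the identity, plus a bounded smooth function.

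So a factor $Z_y$ under the integral can be traded for $M\partial_u$ and integrated by parts. Moving a monomial through $s_y$ thus removes the site $y$ and introduces no new site. Only boundedly many factors of $S_D$ fail to commute with $Z^\alpha$, and the others are contractions. This proves the second claim.

For the first, $1-e(u)$ gains a factor $1/M$ at the cost of one field. Apply this $m$ times. $\square$

Let $\tau_u$ be the Heisenberg evolution of $H$. Let $\tau^R_u$ be that of $\sum_{y\in B(x,R/2)}\min(h_y,R^{1/3})$.

**Lemma 8 (propagation).** *Let $X\in\mathfrak A(x,r)$ be gauge invariant, let $R\ge10r$, and let $\psi=\Pi_{2\gamma}\psi$ be a unit vector. Suppose that each $Xe^{-iuH}\psi$ is within $\epsilon$ of a physical vector $\phi_u$ with $\|\mathsf H^{2j}\phi_u\|\le K$. Then for $|u|\le R^{1/3}$,*
$$\|(\tau_u(X)-\tau_u^R(X))\psi\|\le2\epsilon+C_j(K+\|X\|)R^{3-j/3}.$$

*Proof.* Let $\tilde H$ be obtained from $H$ by truncating the terms in $B(x,R)$ at $R^{1/3}$. By Lemma 5 and Duhamel's formula,
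$$\|(e^{iuH}-e^{iu\tilde H})\phi\|\le C_j|u|R^{2+(1-j)/3}\|\mathsf H^{2j}\phi\|$$
for physical $\phi$. Apply this to $\psi$ and to $\phi_u$. It replaces $\tau_u$ by the evolution of $\tilde H$.

The terms of $\tilde H$ which meet the support of $\tau^R_u(X)$ are bounded by $R^{1/3}$. So the Lieb–Robinson bound [NSY] applies, with velocity $CR^{1/3}$. It shows that the evolution of $X$ by $\tilde H$ is within $Ce^{-cR}\|X\|$ of $\tau^R_u(X)$. $\square$

### 4.3 Exact annihilators

Put
$$\|O\|_{x,\nu}=\|O\|+\sup_{r\ge1}r^\nu\,\mathrm{dist}(O,\mathfrak A(x,r)).$$
The next result says that a local operator which is small on low energy states agrees there with an operator which is small in this norm. It does not assume a gap.

**Proposition 2.** *Fix any exponent $\nu'$.*

(a) *There is $\varkappa>0$ with the following property. Let $B=B^*\in\mathfrak A(x,r)$ be gauge invariant, with $\|B\|\le1$ and $\|B\Pi_{2\gamma}\|\le\epsilon$. Then there is a gauge invariant operator $0\le\chi\le1$ with $\chi\Pi_\gamma=\Pi_\gamma$, such that $B^\flat=B-(1-\chi)B(1-\chi)$ satisfies*
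$$B^\flat\Pi_\gamma=B\Pi_\gamma,\qquad\|B^\flat\|_{x,\nu'}\le Cr^{\nu'+1}\epsilon^\varkappa .$$

(b) *Let $\zeta$ be a real, bounded, rapidly decreasing function. Let $O$ be either the derivative of $h_x$ along the path, or $i[T_y,T_x]$. There is a gauge invariant Hermitian operator $\mathcal D$ with*
$$\mathcal D\,\Pi_\gamma=\int\zeta(u)\tau_u(O)\Pi_\gamma\,du .$$
*The norm $\|\mathcal D\|_{x,\nu'}$ is bounded in the first case and negligible in the second.*

*Proof.* (a) Let $b>0$ be small in terms of $\nu'$. If $r>\epsilon^{-b}$, or if $\epsilon$ is not small, take $\chi=1$. Otherwise we iterate the following step, which does not need $B$ to be Hermitian.

Suppose that $B\in\mathfrak A(x,\epsilon^{-b})$ and $\|B\Pi_E\|\le\epsilon$, where $E\le2\gamma$. Let $S$ be the smoothing operator of $B(x,2\epsilon^{-b})$, with $M=\epsilon^{-b}$ and with order large in terms of $b$. Then $\|(1-S)\Pi_E\|\le\epsilon^{100}$. Put $X=S^*B^*BS$.

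Fields outside the ball commute with $B$. Expanding in commutators with $H$, and using Lemmas 5 and 7, we get
$$\|\mathsf H^{2j}X\Pi_{2\gamma}\|\le C_j\epsilon^{-12bj}.$$

Take $R=\epsilon^{-40b}$. Let $f$ be a Schwartz probability density with $f(0)>0$ and with $\hat f$ supported in $[-1,1]$. For $\delta>0$ put
$$\bar X=\int\delta f(\delta u)\,\tau^R_u(X)\,du\ \in\mathfrak A(x,R).$$
By Lemma 8 with $j$ large, $\bar X$ agrees on $\Pi_{2\gamma}$, up to $\epsilon^{100}$, with the same average of $\tau_u(X)$.

The latter average changes the energy by at most $\delta$. Its compression to $\Pi_E$ has norm at most $4\epsilon^2$. Hence $\|\bar X^{42}\Pi_{E-42\delta}\|\le C\epsilon^{84}$. If $P$ is the spectral projector of $\bar X$ for $[0,\epsilon]$, it follows that
$$\|(1-P)\Pi_{E-42\delta}\|\le C\epsilon^{42}.$$

Now let $\phi=P\phi$ be a unit vector. The function $\langle\phi,\tau^R_u(X)\phi\rangle$ is nonnegative, it is $CR^3$-Lipschitz in $u$, and its average is at most $\epsilon$. So its value at $u=0$ is at most $C(\epsilon R^3/\delta)^{1/2}$. We conclude that
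$$\|BSP\|\le\epsilon^{1/5},\qquad\|(B-BSP)\Pi_{E-42\delta}\|\le\epsilon^{40}.$$

Repeat the step with $B-BSP$ and $\epsilon^{40}$ in place of $B$ and $\epsilon$. At step $i$ take $\delta=\gamma/(100i^2)$, so that $E$ stays above $\gamma$. The norms at most double at each step, which is harmless because $\epsilon$ decreases doubly exponentially. The sum $B'$ of the successive terms $BSP$ satisfies
$$B'\Pi_\gamma=B\Pi_\gamma,\qquad\|B'\|_{x,\nu'}\le\epsilon^{1/6}.$$

Finally put $K=B-B'$ and $\chi=(1+\epsilon^{-1/9}K^*K)^{-1}$. Then $\|B\chi\|\le2\epsilon^{1/18}$. By the resolvent identity, $\mathrm{dist}(\chi,\mathfrak A(x,r'))\le C\epsilon^{1/18}r'^{-\nu'}$ for $r'\ge r$. This proves (a).

(b) Let $r$ be the radius of the support of $O$. By Lemma 5, the norms $\|O^j\Pi_{2\gamma}\|$ and $\|\mathsf H^{j}O\Pi_{2\gamma}\|$ are at most $C_jr^{10j}$ for $j\ge1$. In the first case the coefficients of $O$ contain the weights $w$ of that lemma.

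Let $O_R$ be the compression of $O$ by the spectral projector of $|O|$ for $[0,R]$. Put $\mathcal D_R=\int\zeta(u)\tau_u^R(O_R)\,du$. Its norm is at most $CR$. For $R\ge R_0=Cr^{100}$, Lemma 8 shows that $\mathcal D_R\Pi_{2\gamma}$ is within $C_jR^{-j}$ of the required operator, for every $j$.

By (a), extended by homogeneity, the series
$$\mathcal D=\mathcal D_{R_0}+\sum_{i\ge0}(\mathcal D_{2^{i+1}R_0}-\mathcal D_{2^iR_0})^\flat$$
converges in $\|\cdot\|_{x,\nu'}$. In the second case $O\Pi_{2\gamma}$ is negligible, by Lemmas 5 and 6. There we also replace $\mathcal D_{R_0}$ by $\mathcal D_{R_0}^\flat$. $\square$

## 5. The mass gap

Let $2^{n_0}=\ell^2$, and concatenate the blocking paths starting from $H_{n_0}$.

**Definition 3.** The Hamiltonian $H$ is *regular* if

- it satisfies (M);
- $\mathbf H-E_0$ has no spectrum in $[\gamma/4,\gamma/2]$;
- the spectral projector $\Pi$ of $\mathbf H-E_0$ below $\gamma/4$ is physical and has finite rank.

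In Sections 5.1–5.3 we assume that $H$ and all its predecessors are regular. We also assume that $\Pi$ changes by at most $e^{-L}$ in norm at each earlier jump, where $L$ is the size of the lattice at that jump. We shall deduce stronger properties of $H$.

### 5.1 Estimates at one scale

Blocking leaves behind decoupled oscillators and gauge variables. To accommodate them, we allow an arbitrary extra Hilbert space at each site, with a distinguished unit vector. We call these *spectators*. They are included in the local algebras, and $\Pi$ is tensored with the projector onto the product of the distinguished vectors.

Consider the operators $B=\min(T_y,1)^{1/2}$ and $B=1-S_y$, where now $M=\ell$ and the order is $m$. They are negligible on $\Pi_{2\gamma}$, by Lemmas 5, 6 and 7. Apply Proposition 2(a) with $\nu'=5\nu$.

The *constraints* are the resulting operators $B-B^\flat$, the projectors $Q_v$, and, at each site, the projector onto the complement of the distinguished spectator vector. Every constraint $K$ satisfies $K\Pi=0$. Put $\mathcal K_D=\sum K^*K$, the sum being over the constraints attached to $D$. Write $\mathcal K$ for the full sum.

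**Lemma 9.** *Let $r$ and $R$ be as in Lemma 4, and let $\Psi=\Pi\Psi$ be a unit vector. Then*
$$\big|\,\|R\psi\|-\|R\Psi\|\,\|\psi\|\,\big|\le\|R\|\Big(\ell^C\|\mathcal K_{B(x,10r)}^{1/2}\psi\|+\mathrm{negl}\,\|\psi\|\Big).$$
*If $L\le\ell^4$, then $1-\Pi\le\ell^C\mathcal K$.*

*Proof.* Spectators are removed by projecting them onto their distinguished vectors. Let $D=B(x,10r)$ and $\psi'=S_D\psi$. Then
$$\|\psi-\psi'\|\le\sum_{y\in D}\|(1-S_y)\psi\|.$$
For $y\in B(x,8r)$, Lemma 7 gives $\|T_y^jS_D\|\le C_j\ell^{6j}$. Splitting the spectrum of $T_y$ at $\ell^7$, we get
$$\langle\psi',T_y\psi'\rangle\le\ell^7\langle\psi',\min(T_y,1)\psi'\rangle+\mathrm{negl}\,\|\psi\|^2 .$$
So both $\|\psi-\psi'\|$ and $\|\mathcal T^{1/2}_{B(x,8r)}\psi'\|$ are at most $\ell^C\|\mathcal K_D^{1/2}\psi\|+\mathrm{negl}\,\|\psi\|$. Apply Lemma 4 to $\psi'$ and to $\Psi$.

If $L\le\ell^4$, take $D$ to be the whole lattice. Since $E_0\ge E_*$, regularity gives $1-\Pi\le C\,\mathcal T_D$. Hence
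$$\|(1-\Pi)\psi\|\le\ell^C\|\mathcal K^{1/2}\psi\|+\mathrm{negl}\,\|\psi\| .$$
Applying this to $(1-\Pi)\psi$ removes the last term. $\square$

An error $\epsilon\|\psi\|$ cannot be summed over a large lattice. The next lemma turns it into an operator which annihilates $\Pi$ whenever $R$ does.

**Lemma 10.** *Let $\mathcal Q\ge0$ satisfy $\mathcal Q\Pi=0$. Suppose that $\mathcal Q$ differs negligibly, in $\|\cdot\|_{x,5\nu}$, from a positive operator supported in $B(x,r)$, with $r\le\ell^4$. Suppose that*
$$\|R\psi\|\le A\|\mathcal Q^{1/2}\psi\|+\epsilon\|\psi\|$$
*for all $\psi$, where $A$ and $1/\epsilon$ are at most fixed powers of $\ell$. Put $\chi=(1+A^2\epsilon^{-2}\mathcal Q)^{-1}$. Then $\chi\Pi=\Pi$, and $\chi$ differs negligibly in $\|\cdot\|_{x,5\nu}$ from an element of $\mathfrak A(x,r)$. Moreover*
$$\|R\chi\|\le2\epsilon,\qquad\|R\psi\|\le2A\|\mathcal Q^{1/2}\psi\|+\|R\chi\psi\|.$$

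*Proof.* Use the resolvent identity, together with the inequalities $A\|\mathcal Q^{1/2}\chi\|\le\epsilon$ and $\epsilon\|(1-\chi)\psi\|\le A\|\mathcal Q^{1/2}\psi\|$. $\square$

### 5.2 Renormalization

Let $L>\ell^4$ and $\ell=2^j$. Primes will refer to $H_{n-j}$, whose lattice is coarser by a factor $\ell$.

**Lemma 11.** *There is a unitary $\Theta$ onto the primed system, with additional spectators, such that $\Theta\Pi\Theta^*=\Pi'$. Let $r\ge\ell^3$, with distances measured on $\Lambda_n$. Conjugation by $\Theta^{\pm1}$ takes an operator of norm 1 supported in $B(x,r)$ to within $\mathrm{negl}\cdot r^{-5\nu}$ of one supported in $B(x,2r)$.*

*Proof.* On each segment of the path the form domain is constant and the gap persists. So $\Pi$ is differentiable, and
$$\dot\Pi=i[\mathcal D,\Pi],\qquad\mathcal D=\int\zeta(u)\tau_u(\dot H)\,du ,$$
for the usual quasi-adiabatic filter $\zeta$ [HW, BMNS]. This equation involves only $\mathcal D\Pi$ and its adjoint. We may therefore replace $\mathcal D$ by the sum of the operators of Proposition 2(b), with $\nu'$ as large as we wish. They depend measurably on the parameter.

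The Lieb–Robinson bound for polynomially decaying interactions [NSY] now applies. The flow along a segment takes a unit operator in $\mathfrak A(x,r)$ to within $C_qr^2d^{-q}$ of $\mathfrak A(x,r+d)$, with $q$ as large as we wish.

A jump is implemented by a unitary within $Ce^{-L}$ of 1. The isomorphism of Lemma 2 and the passage to block coordinates enlarge supports by a bounded amount.

Compose these maps over $j$ levels, allowing an enlargement $r/j$ at each level. All the lattice spacings involved are at most $\ell$. The total error is at most $C_qjr^2(j\ell/r)^q$, which suffices. $\square$

Define the rescaled norm
$$|O|_{x,\nu}=\max\Big(\|O\|,\ \sup_{r\ge\ell^2}(r/\ell^2)^\nu\,\mathrm{dist}(O,\mathfrak A(x,r))\Big),$$
and the quantities
$$N_x(\psi)=\sup\{\|R\psi\|:\ R\Pi=0,\ |R|_{x,\nu}\le1\},$$
$$\delta=\sup_x\ \sup\{\mathrm{dist}(\Pi O\Pi,\mathbb R\Pi):\ O=O^*,\ |O|_{x,5\nu}\le1\}.$$

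**Proposition 3.** *If $\nu$ is large enough then, for any choice of spectators,*
$$\sum_xN_x(\psi)^2\le\ell^C\langle\psi,\mathcal K\psi\rangle,\qquad\delta\le(\ell^4/L)^{5\nu-1}. \tag{7}$$

*Proof.* For $L\le\ell^4$ the first bound follows from Lemma 9, and the second is trivial. For larger $L$ we use induction.

Put $\mathcal S=\sum_xN_x(\psi)^2$ and $\mathcal E=\langle\psi,\mathcal K\psi\rangle$. Let $\mathcal S'$ and $\mathcal E'$ be the same quantities for $\Theta\psi$ in the primed system.

**From fine to coarse.** Let $R\Pi=0$ and $|R|_{x,\nu}\le1$. Then $R$ is within $2\ell^{-\nu}$ of an element of $\mathfrak A(x,\ell^3)$. By Lemma 9, the hypothesis of Lemma 10 holds with
$$\mathcal Q=\mathcal K_{B(x,10\ell^3)},\qquad A=\ell^C,\qquad\epsilon=5\ell^{-\nu}.$$
The operator $R\chi$ annihilates $\Pi$ and has norm at most $10\ell^{-\nu}$. For $r\ge\ell^3$, its distance from $\mathfrak A(x,r)$ is at most $C(\ell^2/r)^\nu$.

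Passing to the primed lattice divides distances by $\ell$. By Lemma 11,
$$|\Theta R\chi\Theta^*|'_{x',\nu}\le C\ell^{-\nu},$$
where $x'$ is the coarse site nearest to $x$. Hence
$$N_x(\psi)\le\ell^C\|\mathcal Q^{1/2}\psi\|+C\ell^{-\nu}N'_{x'}(\Theta\psi).$$
Each $x'$ arises from $O(\ell^2)$ sites $x$. Squaring and summing gives
$$\mathcal S\le\ell^{C_0}\mathcal E+\ell^{3-2\nu}\mathcal S'. \tag{8}$$

**From coarse to fine.** Let $K'$ be a primed constraint near $x$, and let $R=\Theta^*K'\Theta$. It annihilates $\Pi$. For $r\ge4\ell^3$ it is within $\mathrm{negl}\cdot r^{-\nu}$ of $\mathfrak A(x,r)$.

So Lemmas 9 and 10 apply with $\epsilon=\ell^{-2\nu}$, and $|R\chi|_{x,\nu}\le C\ell^{-\nu}$. Thus
$$\|K'\Theta\psi\|\le\ell^C\|\mathcal K^{1/2}_{B(x,40\ell^3)}\psi\|+C\ell^{-\nu}N_x(\psi),$$
and therefore
$$\mathcal E'\le\ell^{C_0}\mathcal E+\ell^{1-2\nu}\mathcal S. \tag{9}$$

**Closing the induction.** The exponent $C_0$ does not depend on $\nu$. Take it large enough to cover the case $L\le\ell^4$ as well, and take $\nu\ge C_0+4$. If $\mathcal S'\le\ell^{C_0+1}\mathcal E'$, then (8) and (9) give
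$$\mathcal S\le2\ell^{C_0}\mathcal E+\tfrac12\mathcal S .$$
Since $\mathcal S$ is finite, $\mathcal S\le\ell^{C_0+1}\mathcal E$.

**Indistinguishability.** Let $O=O^*$ satisfy $|O|_{x,5\nu}\le1$. Approximate it within $2\ell^{-5\nu}$ by a Hermitian $O_0\in\mathfrak A(x,\ell^3)$. Take $\chi$ as in the first step, but with $\epsilon=\ell^{-5\nu}$.

Apply Lemma 9 to $(O_0+2)^{1/2}$ and to the vectors $\chi\psi$. This gives a scalar $c$ with $\|\chi(O-c)\chi\|\le C\ell^{-5\nu}$. The operator $\chi(O-c)\chi$ has the same compression to $\Pi$ as $O-c$. As before, its image in the primed system has norm $|\cdot|'_{x',5\nu}\le C\ell^{-5\nu}$. Hence $\delta\le\ell^{1-5\nu}\delta'$. $\square$

### 5.3 Improvement of the bounds

We now dispense with spectators.

**Proposition 4.** *The spectrum of $\mathbf H-E_0$ on $\Pi$ lies in $[0,L^{-\nu}]$, and $\mathbf H-E_0\ge\gamma(1-\Pi)$. On all of $\mathcal H$,*
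$$\mathbf H-E_0\ge c_*\mathcal Z_y-C_*, \tag{10}$$
*where $c_*$ and $C_*$ do not depend on the constants in (M).*

*Proof.* Cut the spectrum of $T_x$ into $[0,1]$ and dyadic intervals. This writes $T_x=\sum_iT_{x,i}$ with $0\le T_{x,i}\le2^i$. By Lemma 6, $\|T_{x,i}\Pi_{2\gamma}\|\le2^{-ij}\,\mathrm{negl}$ for every $j$.

By Proposition 2(a), the operator $C_x=\sum_iT_{x,i}^\flat$ is negligible in $\|\cdot\|_{x,5\nu}$. By the definition of $\flat$,
$$T'_x=T_x-C_x\ge0,\qquad T'_x\Pi=0 .$$

Let $f$ be a real Schwartz function with $\int f=1$ and with $\hat f$ supported in $(-\gamma/4,\gamma/4)$. By regularity, $\bar T_x=\int f(u)\tau_u(T_x)\,du$ maps the range of $\Pi$ into itself. Integration by parts gives a bounded, rapidly decreasing $\zeta$ such that
$$(T_x-\bar T_x)\Pi=\sum_y\int\zeta(u)\,\tau_u(i[T_y,T_x])\,\Pi\,du .$$
Let $\mathcal D_{xy}=-\mathcal D_{yx}$ be the operators which Proposition 2(b) attaches to these integrals. Put $v_x=C_x-\sum_y\mathcal D_{xy}$. Then
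$$\mathbf H=E_*+\sum_xT'_x+4\gamma\sum_vQ_v+\sum_xv_x .$$
Each $v_x$ is Hermitian and negligible in $\|\cdot\|_{x,5\nu}$. It commutes with $\Pi$, because $v_x\Pi=\bar T_x\Pi$.

By the second bound in (7), we can write
$$v_x=e_x+\Pi(v_x-e_x)\Pi+\tilde v_x ,$$
where $e_x$ is a scalar and the middle term has norm at most $\mathrm{negl}\cdot L^{1-5\nu}$. Then $\tilde v_x\Pi=0$, and $\|\tilde v_x\|_{x,4\nu}$ is negligible.

For positive operators, $\|X^{1/4}-Y^{1/4}\|\le\|X-Y\|^{1/4}$. So $|\tilde v_x|^{1/2}$ is negligible in $\|\cdot\|_{x,\nu}$, and it annihilates $\Pi$. The first bound in (7) gives
$$\pm\sum_x\tilde v_x\le\mathrm{negl}\cdot\mathcal K. \tag{11}$$

Next let $K$ be a constraint at $x$, and let $\mathcal Q$ be the sum of the $T'_y$ and $Q_v$ in $B(x,8\ell)$. By Lemmas 4 and 6,
$$\|K\psi\|\le\ell^C\|\mathcal Q^{1/2}\psi\|+\mathrm{negl}\,\|\psi\| .$$
Lemma 10 replaces the last term by $\mathrm{negl}\cdot N_x(\psi)$. Square, sum, and absorb this term using (7). We obtain
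$$\mathcal K\le\ell^C\Big(\sum_xT'_x+\sum_vQ_v\Big). \tag{12}$$

Put $E_1=E_*+\sum_xe_x$. By (11) and (12),
$$\mathbf H-E_1\ge\tfrac12\sum_xT'_x+2\gamma\sum_vQ_v-\tfrac12L^{-\nu},\qquad\|(\mathbf H-E_1)\Pi\|\le\tfrac12L^{-\nu}.$$
This bounds the width of the band. With (4) it gives (10). It also shows that non-physical states have energy above $E_0+\gamma$.

Finally, the constraints were constructed to annihilate all of $\Pi_\gamma$. The operator $1-\Pi$ has a finite norm $|\cdot|_{x,\nu}$, since the lattice is finite. So (7) gives $(1-\Pi)\Pi_\gamma=0$. $\square$

### 5.4 Proof of Theorem 1

We take $c_1$ small and $C_1$ large, in terms of $c_*,C_*$ and the constants in (2) and (4). We must show that every Hamiltonian on the path is regular.

**The first lattice.** Let $L=\ell^2$. Fix the gauge on a maximal tree and linearize at the trivial connection, as in Lemma 4. The linear fields span a symplectic subspace of the canonical variables.

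Take their Fock vacuum, tensored with a Gaussian vector for the complementary variables, the same in each colour. This vector is invariant under the residual group $G$. After a cutoff to the chart, it gives a physical state in which $\sum_xT_x$ has negligible expectation. So $E_0-E_*$ is nonnegative and negligible, and (4) gives (M).

By Lemma 6, all physical energies below $E_0+2\gamma$ are negligibly close to $E_0$. Non-physical energies are at least $E_*+4\gamma$. The low spectrum is discrete, because the magnetic energy exceeds $ck$ outside a compact subset of $\mathcal C$. So $H_{n_0}$ is regular.

**Along a segment.** The forms depend continuously on the parameter, relative to $H+1$. So the conclusions of Proposition 4 pass to limits, and they imply regularity at nearby parameters. Regularity therefore propagates along the whole segment.

**The jump.** By the preceding step, Proposition 4 holds for $H_t^c$ for all $t>0$. The forms $\mathbf H^c_t$ and $\mathbf H_t^f$ decrease to forms with the same closure. Indeed, by Friedrichs' lemma and completeness, both form domains are cores for the maximal domain of the limit. So their min–max values have the same limits.

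Hence $\mathbf H^f_t$ has the required spectrum when $t$ is small. The two projectors $\Pi$ converge strongly to the same limit. All three have the same finite rank, so the convergence holds in norm. We choose $t_0$ accordingly.

Let $h_t$ be one of the squares in the definition of $H^c_t$. By (10), $\mathbf H^c_t-c\,h_t\ge E_0-C$, where we may take $c\le1$. This passes to the limit form, and then by monotonicity to $\mathbf H^f_t$. So $H^f_{t_0}$ satisfies (M).

**The next level.** Suppose that Proposition 4 holds for $H_{n-1}$. In block coordinates, let $Q_v^c$ be the Gauss projector of $H_{n-1}$ at an old vertex $v$. Let $Q_P$ be the projector onto the excited states of $H_P^{osc}$. These projectors commute with each other and with the $Q_v$, and
$$Q^c_v\le Q_v+\sum_uQ_u+\sum_PQ_P .$$
The sums are over the new vertices and the blocks attached to $v$. Each of these is attached to exactly one old vertex.

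Subtract the ground energies of the oscillators. Since their gap is at least $10\gamma$, we have $\mathbf H^{dec}\ge\mathbf H_{n-1}+\frac12\sum_PH_P^{osc}$. There are three kinds of sector.

- If all $Q_u$ and $Q_P$ vanish, then $\mathbf H^{dec}=\mathbf H_{n-1}$.
- If some $Q_v^c$ is nonzero, the energy exceeds the ground energy by at least $\gamma$, by Proposition 4 for $H_{n-1}$.
- In the remaining sectors an oscillator or a new vertex costs at least $4\gamma$.

So $\Pi$ is the projector of $H_{n-1}$ tensored with a product state, and the gap is at least $\gamma$. Since $H^{gauge}$ vanishes on physical vectors, (10) for $H_{n-1}$ gives (M). Thus $H^{dec}$ is regular.

By induction, Propositions 3 and 4 hold for every $H_n$ with $n\ge n_0$, and the rank of $\Pi$ never changes. Take $\nu\ge N+1$. Part 1 of the theorem follows from Proposition 4, and part 2 from the second bound in (7). $\square$

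## 6. The number of ground states

By Theorem 1 we may work on the fixed lattice $\Lambda_{n_0}$ and let $k\to\infty$. We use three known results.

- **Lichnerowicz formula** (see [MM]). Let $X$ be a compact symplectic orbifold, with a compatible metric and a prequantum bundle. The Spin$^c$ Dirac operator twisted by the $k$-th power of the bundle has square $\Delta_k-\pi k\dim X+4\pi k\deg+O(1)$.
- **Quantization commutes with reduction** [MS]. If $X$ is a Hamiltonian $G$-orbifold, the invariant part of the index of this operator is the Riemann–Roch number of the possibly singular quotient $X/\!/G$.
- **Verlinde formula** [AMW]. For the moduli space of flat $G$-connections on $\Sigma$, this Riemann–Roch number is $\sum_\mu S_{0\mu}^{2-2g}$.

*Proof of Theorem 2.* **The count does not depend on the quadratic form.** States of bounded energy concentrate near the flat connections. We may therefore impose Dirichlet conditions on a small invariant neighbourhood of them.

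Let $A(U)$ be any smooth, invariant, positive definite form in the fields, not necessarily local. Put $H_A=\langle Z,AZ\rangle$. A flat connection is trivial on discs, so Lemma 3 holds at every flat connection. Thus $a$ and $\Gamma(U)$ are defined smoothly in the neighbourhood.

By (3), $H_A-\mathrm{tr}\,\Gamma(U)\ge-o(1)$ on all sections. Now apply the proof of Lemma 6, without weights or truncations. It shows that a physical eigenvalue of $H_A-\mathrm{tr}\,\Gamma(U)$ lying below a small fixed constant is $o(1)$.

These estimates are uniform for $A$ in a compact family. The admissible forms $A$ make up a convex set. So, for large $k$, the number of small eigenvalues is the same for any two given forms.

For the form of $H_{n_0}$, the entries of $\Gamma$ depend on the connection in an exponentially local way. Hence $\mathrm{tr}\,\Gamma(U)$ is constant on flat connections, up to a negligible error. The common number of small eigenvalues is therefore the rank of $\Pi$.

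**Reduction to one face.** Cut $\Sigma$ along a subgraph into a single disc. Choose the subgraph so that, after collapsing a tree, the boundary word is $\Phi=\prod_i[A_i,B_i]$. Extend the tree to a maximal tree and fix the gauge on it.

The remaining variables are a point of $G^{2g}$ and the holonomies of all plaquettes but one. Let $X\subset G^{2g}$ be the open set where $\Phi$ is near 1. With the form $\omega$ of the one-face complex, $X$ is the extended moduli space. It is symplectic, its moment map is $\log\Phi$, and $X/\!/G$ is the moduli space [J, AMM].

Apply the proof of Lemma 2 to the disc. Near flat connections it identifies $\mathcal L$ with the pull-back of a prequantum bundle on $X$, up to a 1-form which vanishes at flat connections.

Near $\Phi^{-1}(1)$ this prequantum bundle is unique, because $\mathrm{Hom}(\pi_1\Sigma,G)$ is simply connected. Indeed, the based gauge group is connected. For $g\ge1$ the flat connections are a deformation retract of the semistable ones, whose complement has complex codimension at least 2 [AB, R].

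Now choose $H_A$ to be the sum of

- $k^{-1}\Delta_k$ on $X$, for a compatible invariant metric;
- harmonic oscillators in the remaining holonomies;
- $\hbar^2$ times the Casimir operator of the gauge group.

The last term vanishes on physical vectors. It makes $A$ positive definite, since the residual Gauss law controls $\log\Phi$. The function $\mathrm{tr}\,\Gamma$ is constant on flat connections. It equals $\pi\dim X$ plus the zero-point energy of the oscillators.

By the Lichnerowicz formula, $k^{-1}\Delta_k\ge\pi\dim X-o(1)$. So the oscillators must be in their invariant ground state. The rank of $\Pi$ is thus the number of small eigenvalues of $k^{-1}\Delta_k-\pi\dim X$ on invariant sections over $X$.

**The index.** Perform a non-abelian symplectic cut [Me, MS]. It replaces $X$ by a compact prequantized Hamiltonian $G$-orbifold, which agrees with $X$ near the zero level of the moment map $\mu$. On invariant sections, Kostant's formula gives $k^{-1}\Delta_k\ge ck|\mu|^2$. So low eigensections concentrate near the zero level, and the cut does not change the count.

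By the Lichnerowicz formula, the Dirac operator has no small eigenvalues in odd degree. Its small eigenvalues in even degree are therefore exactly zero. Up to an error $o(k)$, they correspond to the small eigenvalues of $\Delta_k-\pi k\dim X$ in degree zero. So the rank of $\Pi$ is the invariant part of the index. The other two quoted results identify it with $\sum_\mu S_{0\mu}^{2-2g}$. $\square$
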